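\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{tmmain}{Main Theorem}
\newtheorem*{tmnl}{Theorem}
\newtheorem{tm}{Theorem}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem*{assume}{Assumption}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[tm]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cExt}{\mathcal{E}xt}
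\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Fourier--Mukai duality holds for every Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Mukai's duality for the smooth fibers of a projective Lagrangian fibration extends across all singular fibers, including reducible and nonreduced ones. The dual is a symplectic variety equipped with a twisted noncommutative crepant resolution, and the Poincar\'e sheaf is Cohen--Macaulay. We deduce this from a finiteness theorem for stable sheaves on a singular fiber, which we prove by a degeneration in characteristic $p$.
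\end{abstract}
\maketitle

The subject of this paper is duality for a degenerating family of abelian varieties. The classical statement is Mukai's theorem \cite{Muk}. If $A$ is an abelian variety and $\cP$ is the Poincar\'e bundle on $A\times\Pic^0(A)$, then
\begin{equation}\label{Eqn: Mukai}
D^b(\Pic^0(A))\to D^b(A),\qquad E\mapsto R\mathrm{pr}_{A*}(\cP\otimes E)
\end{equation}
is an equivalence. When $A$ degenerates, one can ask for the Picard scheme of the singular fiber. The autoduality theorems of Esteves--Gagn\'e--Kleiman \cite{EGK} and Kass \cite{Kas} answer this question for compactified Jacobians and for stable semiabelic varieties. That Picard scheme is usually not proper, and the harder problem is to complete it so that \eqref{Eqn: Mukai} remains an equivalence.

We solve this problem for Lagrangian fibrations $\pi\colon X\to B$, with no condition on the singular fibers, on the polarization, or on the existence of a section. The dual $Y$ is the normalized closure of the dual abelian scheme in a moduli space of semistable sheaves on the fibers of $\pi$.

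\begin{tmmain}[Duality]
Let $\pi\colon X\to B$ be a projective Lagrangian fibration of a smooth complex symplectic variety of dimension $2n$. Then $Y$ is a symplectic variety, and $Y\to B$ is projective and equidimensional. There are a coherent sheaf of $\cO_Y$-algebras $\cA$ and a coherent sheaf $\cP$ of right $\cA$-modules on $X\times_BY$ with the following properties.
\begin{enumerate}
\item $\cP$ induces an equivalence $D^b(Y,\cA)\cong D^b(X)$ that extends Mukai's equivalence for the smooth fibers.
\item $\cP$ is maximal Cohen--Macaulay, flat over $X$, and flat over $\cA$.
\item $\cA$ is a twisted noncommutative crepant resolution of $Y$: it is maximal Cohen--Macaulay, has global dimension $2n$, and is Azumaya over the smooth locus of $Y$. That locus consists exactly of the points representing stable sheaves.
\end{enumerate}
\end{tmmain}

This combines Theorem~\ref{Theorem: Criterion} with Corollaries~\ref{Co: Duality} and \ref{Co: Symplectic}. If every point of $Y$ represents a stable sheaf, then $Y$ is smooth and $\cA$ only records a Brauer class. In general $Y$ need not have a crepant resolution, so a noncommutative one in the sense of \cite{VdB} is needed (Remark~\ref{Remark: Sharp}).

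The theorem applies to every Lagrangian fibration of a projective hyperk\"ahler manifold, of known deformation type or not, and to every Hitchin system with smooth symplectic total space. The pair $(Y,\cA)$ depends on a stability condition, but by the theorem its derived category does not. This parallels Kass's result that the identity component of the Picard scheme of a compactified Jacobian is independent of the stability condition.

We now review what was known. Bridgeland--Maciocia \cite{BM} treated fine relative moduli spaces on threefolds, and Sawon \cite{Saw} took up the problem for symplectic manifolds and solved it for certain fourfolds. Arinkin \cite{Ari} proved duality for compactified Jacobians of integral planar curves, and Melo--Rapagnetta--Viviani \cite{MRV} extended this to reduced curves. There are recent results for compactified Pryms \cite{Lar,Yu}, for Hilbert schemes of elliptic surfaces (see \cite{Bai}), and for open parts of Hitchin systems of type A \cite{Tod}. That the dual should in general be an orbifold or a noncommutative space is suggested by the work of Donagi--Pantev \cite{DP}, Kim \cite{Kim}, and P\u{a}durariu--Toda \cite{PT}. For abstract Lagrangian fibrations, the closest result is that of Arinkin--Fedorov \cite{AF}. Assuming that the fibers are integral, they embed the twisted derived category of the nonproper space $\Pic^\tau(X/B)$ in that of $X$. The existence of a full duality is raised as an open problem in \cite[Section~2.3]{MSY} and \cite[Question~1]{Bai}.

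Our proof has two parts. In Section~\ref{Section: Criterion} we show, using only that $\omega_X$ is trivial, that duality follows once each sheaf parametrized by $Y$ is orthogonal to all but finitely many others. The second part supplies this orthogonality. Call a semistable sheaf on a fiber \emph{balanced} if its Hilbert polynomial, computed with $\sqrt{\td}$ in place of $\td$, is a monomial of degree $n$.

\begin{tmnl}[Finiteness]
Balanced sheaves are Cohen--Macaulay. A stable balanced sheaf has nonzero $\Ext$ groups with only finitely many stable balanced sheaves of any given multiplicity.
\end{tmnl}

This is contained in Theorem~\ref{Theorem: Finiteness}. To prove it, we reduce modulo a large prime $p$ and construct in Section~\ref{Section: Degeneration} a one-parameter family of algebras. Modules over the general member are sheaves on the Frobenius twist of the fiber. Modules over the special member are, up to nilpotents, sheaves on the fiber itself. Passing to the limit takes balanced sheaves to balanced sheaves of the same multiplicity, but it makes the degree of any counterexample grow with $p$. This contradicts boundedness.

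Arinkin's argument rests on the description of a compactified Jacobian as a moduli space and on Haiman's work on Hilbert schemes. Ours uses the symplectic form instead, and it borrows several ideas. Quantization in characteristic $p$ was first used to produce derived equivalences by Bezrukavnikov and Kaledin \cite{BK,Kal}. Our algebras are a variant, rescaled in the manner of Fedosov, of the central reductions of differential operators in \cite{BKTV,BV}. We split them by the exponential twisting of \cite{LSZ,OV}. Playing Frobenius against boundedness is the method of the Higgs--de Rham flow of Lan--Sheng--Zuo, as used by Langer \cite{La15}.

Finally, we comment on the scope of the result.
\begin{assume}
The total space $X$ is smooth and symplectic over $\C$.
\end{assume}
We prove nothing about abelian fibrations that are not Lagrangian. We also do not identify $Y$ with a dual given in advance, such as the Hitchin system of the Langlands dual group.

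\section*{Notation and conventions}

A \textbf{Lagrangian fibration} is a projective morphism $\pi\colon X\to B$ of quasi-projective complex varieties with the following properties: $X$ is smooth of dimension $2n>0$ and carries a closed nondegenerate algebraic $2$-form $\sigma$; $\pi_*\cO_X=\cO_B$; the fibers have pure dimension $n$; and $\sigma$ pulls back to zero on every smooth variety mapping to a fiber. By Matsushita \cite{Mat}, it suffices to impose the last two conditions on the general fiber. The base $B$ is normal but may be singular. We let $B^\circ\subset B$ be a smooth dense open subset over which $\pi$ is smooth, and $X^\circ$ its preimage, a torsor under an abelian scheme. A \textbf{symplectic variety} is a normal variety with a symplectic form on its smooth locus that extends to a resolution.

Fix a very ample line bundle $L$ on $X$. Fix also a class $\beta\in\Pic(X)_\Q$ whose restriction to the smooth fibers is numerically the class of a line bundle. The introduction describes the case $\beta=0$. Put
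$$\td=\td(X),\qquad \theta=\td^{1/2}e^{-\beta}\in CH^*(X)_\Q .$$

\begin{lm}\label{Lemma: Bundle}
On a smooth quasi-projective variety, every class $1+\nu\in CH^*_\Q$ with $\nu$ of positive codimension equals $\ch(G)/\rk G$ for some vector bundle $G$.
\end{lm}
\begin{proof}
The set of classes $\ch(G)/\rk G$ is closed under products and rational convex combinations. A vector bundle $V$ is a quotient of a sum of copies of some $L^{-a}$, and this sum is a subbundle of a trivial bundle. So $m[\cO]-[V]$ is the class of a vector bundle for $m\gg0$. Our set therefore contains $1+\nu'/m$ for every $\nu'$ of positive codimension and $m\gg0$. By convexity it contains a neighborhood of $1$ in the finite-dimensional space $1+\nu\Q[\nu]$. Hence it contains $(1+\nu)^{1/m}$ for $m\gg0$, and so $1+\nu$.
\end{proof}

Choose $G$ with $\ch(G)/\rk G=\theta/\td$. For a sheaf $Q$ supported on a fiber, set
$$h_Q(a)=\frac{\chi(Q\otimes G\otimes L^a)}{\rk G}=\int_X\ch(Q)\,\theta\,e^{aL}.$$
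\textbf{Stability} always means Gieseker stability for this polynomial. We call $Q$ \textbf{balanced of multiplicity $r$} if it is semistable and $h_Q(a)=ra^n/n!$. Here $r$ is a positive integer. The Jordan--H\"older factors of a balanced sheaf are balanced.

We use the following facts about a coherent sheaf of algebras $\Lambda$ on a scheme that is projective, with geometrically connected fibers, over an excellent base. Semistable $\Lambda$-modules with Hilbert polynomial $P$ have a \textbf{moduli space} of finite type over the base. It is a GIT quotient, and its geometric points are S-equivalence classes (\cite[Theorem~4.7]{Sim}, \cite[Theorem~1.1]{La14}). Its stable locus commutes with base change and has a universal family \'etale locally. For $a'\gg a\gg0$, a power of the line bundle
\begin{equation}\label{Eqn: Ample}
\det R\Gamma(Q(a'))^{P(a)}\otimes\det R\Gamma(Q(a))^{-P(a')}
\end{equation}
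descends to a relatively ample line bundle. The moduli space is projective. Indeed, since $\Lambda$ is coherent, a module over the generic point of a discrete valuation ring has a flat coherent extension, and Langton's algorithm, run with $\Lambda$-submodules, makes the special fiber semistable (\cite[Theorem~2.B.1]{HL}, \cite[Section~5.1]{La14}). Replacing $\Lambda$ by $\Lambda\otimes\cEnd(G)$ gives the same facts for Hilbert polynomials twisted by a bundle $G$. The moduli space of a fiber maps to the fiber of the moduli space by a finite bijection that is an isomorphism on stable loci, and we do not distinguish the two.

Derived categories carry their dg enhancements. We identify continuous functors with their kernels, and natural transformations with morphisms of kernels \cite{Toe}.

\section{A criterion for duality}\label{Section: Criterion}

In this section we construct $Y$, $\cA$, and $\cP$, and we prove duality under Hypothesis~\ref{Hypothesis} below. The later sections show that the hypothesis always holds.

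Let $\mathfrak M$ be the $B$-stack of balanced sheaves on the fibers of $\pi$ whose multiplicity is the degree of a smooth fiber, and let $M$ be its moduli space. The Chern classes of $X$ vanish on smooth fibers, so line bundles of class $\beta$ on these fibers are balanced and stable. They form an open substack of $\mathfrak M$. This substack is a $\mathbf G_m$-gerbe over a torsor $Y^\circ$ under $\Pic^0(X^\circ/B^\circ)$, and the torsor is trivial if $\beta=0$. Let $\fY$ be the normalization of its closure. Being finite over $\mathfrak M$, it has a good moduli space $q\colon\fY\to Y$ \cite{Alp}. Thus $q_*$ is exact and preserves coherence, and $Y$ is the normalized closure of $Y^\circ$ in $M$. For $y\in Y(\C)$, let $Q_y$ be the corresponding polystable sheaf.

Let $\cU$ be the universal sheaf on $X\times\fY$. For $a\gg0$, put $T=\bigoplus_{i=0}^{2n}L^{-a-i}$. This bundle generates the derived category of every open subset of $X$, and $\cV=R\mathrm{pr}_{\fY*}(T^\vee\otimes\cU)$ is a vector bundle. Define
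$$\cA=q_*\cEnd(\cV),\qquad \cP=(1\times q)_*(\cU\otimes\cV^\vee),\qquad \Phi(E)=R\mathrm{pr}_{X*}(\cP\otimes^L_\cA E).$$
Then $\cA$ is torsion-free, is Azumaya where $Q_y$ is stable, and has center $\cO_Y$. The sheaf $\cP$ lives on $X\times_BY$. The functor $\Phi\colon D(Y,\cA)\to D(X)$ is defined on quasi-coherent complexes of left $\cA$-modules.

\begin{lm}\label{Lemma: Basic}
We have $\RHom(T,\Phi E)=R\Gamma(Y,E)$, and $\Phi$ is an equivalence over $B^\circ$. If $\Sigma$ is a simple $\cA$-module supported at $y$, then $\Phi\Sigma$ is a direct summand of $Q_y$. Consequently $\cP$ is flat over $\cA$ and perfect over $\cO_X\boxtimes\cA^{\mathrm{op}}$.
\end{lm}
\begin{proof}
The formula follows from $R\mathrm{pr}_{Y*}(T^\vee\otimes\cP)=\cA$. \'Etale locally on $B^\circ$, the functor $\Phi$ is the composite of a Morita equivalence, Mukai's equivalence for an abelian scheme \cite{Muk}, and a twist by a line bundle.

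Let $z$ be the closed point of $\fY$ over $y$. By exactness of $q_*$, the stalk $\cA_y$ surjects onto the semisimple algebra $\End(\cV_z)^{\operatorname{Aut}(z)}$. Elements of the kernel are nilpotent modulo $\mathfrak m_y$ by the Cayley--Hamilton theorem, so the kernel is the radical. Hence $\Sigma$ is a summand of $\cV_z$. The evaluation map $\Phi(\cV_z)\to Q_y$ is an isomorphism, because $\RHom(T,-)$ turns it into the identity of $\cV_z$. So $\Phi\Sigma$ is a summand of $Q_y$, and in particular a sheaf. The local criterion for flatness and the smoothness of $X$ give the last assertion.
\end{proof}

\begin{hypothesis}\label{Hypothesis}
For each $y\in Y(\C)$, only finitely many $y'\in Y(\C)$ satisfy $\Ext^*_X(Q_y,Q_{y'})\ne0$.
\end{hypothesis}

The condition on $(y,y')$ is symmetric by Serre duality, since $\sigma^n$ trivializes $\omega_X$.

\begin{tm}[Criterion]\label{Theorem: Criterion}
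Assume Hypothesis~\ref{Hypothesis}. Then $\Phi$ restricts to an equivalence $D^b(Y,\cA)\cong D^b(X)$. The algebra $\cA$ is maximal Cohen--Macaulay of global dimension $2n$. The variety $Y$ has rational singularities, and $\omega_Y$ is trivial locally over $B$. Moreover, $Y$ is smooth at $y$ if and only if $\cA$ is Azumaya at $y$, if and only if $Q_y$ is stable.
\end{tm}
\begin{proof}
We use Serre duality to write down a candidate inverse to the unit of adjunction. The hypothesis then lets us check that it is an inverse by restricting to $B^\circ$. We may assume that $B$ and $B^\circ$ are affine.

\emph{Step 1: adjoints.} Since $\cP$ is perfect with support proper over $Y$, the functor $\Phi$ has a left adjoint $\Psi$, with kernel $\cP^\vee[2n]$. Let $\iota\colon\id\to\Phi\Psi$ and $\varepsilon\colon\Psi\Phi\to\id$ be the unit and counit. Since $\Phi$ preserves perfect complexes, it also has a continuous right adjoint $\Psi'$, with unit $\iota'$ and counit $\varepsilon'$. Let $W$ denote derived tensor product over $\cA$ with the bimodule complex $R\cHom_Y(\cA,\omega_Y^\bullet)[-2n]$. Write $\mathbf D$ for Grothendieck duality on $B$. For perfect $E$ and $E'$, duality for $X\to B$ and $Y\to B$ gives
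\begin{align*}
\RHom(\Phi E,E')&=\mathbf D\RHom(E',\Phi E)[-2n]\\
&=\mathbf D\RHom(\Psi E',E)[-2n]=\RHom(E,W\Psi E').
\end{align*}
So $\Psi'=W\Psi$. Let $\kappa\colon\Phi\Psi\to\id$ be adjoint to the composite
$$\Psi\xrightarrow{\ \iota'\Psi\ }\Psi'\Phi\Psi=W\Psi\Phi\Psi\xrightarrow{\ W\varepsilon\Psi\ }W\Psi=\Psi'.$$
The second arrow is a left inverse of $\Psi'\iota$. Over $B^\circ$, where $\iota$ is invertible, the composite is therefore $\Psi'\iota^{-1}\circ\iota'\Psi$. Thus $\kappa=\iota^{-1}$ over $B^\circ$. In particular $\kappa\circ\iota\in\End(\id)=\Gamma(X,\cO_X)$ equals $1$.

\emph{Step 2: the identity $\kappa\Phi=\Phi\varepsilon$.} The kernel $\cK$ of $\Psi\Phi$ is a bounded coherent complex of $\cA$-bimodules on $Y\times Y$, supported on $Y\times_BY$. The simple bimodules are the $\Hom_\C(\Sigma,\Sigma')$ with $\Sigma,\Sigma'$ simple, and
$$\RHom(\cK,\Hom_\C(\Sigma,\Sigma'))=\RHom_X(\Phi\Sigma,\Phi\Sigma').$$
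By Lemma~\ref{Lemma: Basic}, the right side has no cohomology in negative degrees. Hence $\cK$ has none in positive degrees. By the same lemma and Hypothesis~\ref{Hypothesis}, the support of $\cK$ is finite over both factors. The direct image that defines the convolution $\cK\circ\cK$ is therefore exact, and $\cK\circ\cK$ also has no cohomology in positive degrees. So
$$\Hom(\Phi\Psi\Phi,\Phi)=\Hom(\Psi\Phi\Psi\Phi,\id)=\Hom(H^0(\cK\circ\cK),\Delta_*\cA).$$
As $\cA$ is torsion-free, an element of this group is determined by its restriction over $B^\circ$. There $\kappa\Phi$ and $\Phi\varepsilon$ are both inverse to $\iota\Phi$. Hence they are equal.

\emph{Step 3: the equivalence.} By naturality of $\kappa$ and Step 2,
$$\iota\circ\kappa=\kappa\Phi\Psi\circ\Phi\Psi\iota=\Phi\varepsilon\Psi\circ\Phi\Psi\iota=\id.$$
So $\iota$ is an isomorphism, and therefore so is $\Phi\varepsilon$. For simple $\Sigma$, the cone of $\varepsilon_\Sigma$ has finite support and is killed by $\Phi$. By Lemma~\ref{Lemma: Basic} it is killed by $R\Gamma$, so it vanishes. Now let $E$ be perfect and let $E'$ be the cone of $\varepsilon_E$. For every simple $\Sigma$,
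$$\RHom(\Sigma,E')=\RHom(\Psi\Phi\Sigma,E')=\RHom(\Phi\Sigma,\Phi E')=0.$$
Since $E'$ is bounded and coherent, $E'=0$. Thus $\Phi$ is an equivalence.

\emph{Step 4: the algebra.} By the equivalence and Serre duality, $\Ext^i(\Sigma,\Sigma')=0$ for $i>2n$, while $\Ext^{2n}(\Sigma,\Sigma)\ne0$. So every simple module has projective dimension $2n$. Hence $\cA$ has global dimension $2n$, and the compact objects on both sides are the bounded coherent complexes. Stafford--Van den Bergh \cite[Theorem~1.1]{SVdB} show that if a prime affine $\C$-algebra is finite over its center and all its simple modules have the same finite projective dimension, then the center has rational singularities. So $Y$ has rational singularities.

Since $\Psi\cong\Psi'$, we have $W\cong\id$. This says that $\cA$ is maximal Cohen--Macaulay and that $\cHom_Y(\cA,\omega_Y)\cong\cA$ as bimodules. The central sections of the left side are the products of sections of $\omega_Y$ with the reduced trace. Hence $\omega_Y\cong\cO_Y$, and the trace form identifies $\cA$ with $\cHom_Y(\cA,\cO_Y)$. At a smooth point of $Y$, the algebra $\cA$ is thus locally free with nondegenerate trace form, so it is Azumaya. Conversely, an Azumaya algebra of finite global dimension has regular center. Finally, if $\cA$ is Azumaya at $y$, then $\cV_z$ is simple because its dimension is the degree of $\cA$. Then $\End(Q_y)=\C$, and the polystable sheaf $Q_y$ is stable.
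\end{proof}

\begin{rmk}\label{Remark: Sharp}
One cannot always replace $\cA$ by a crepant resolution of $Y$. Let $C$ be an elliptic curve. Let $X$ be the quotient of $(T^*C)^3$ by the free involution that acts by $-1$ on the first two factors and by a translation of order $2$ on the third. It has a Lagrangian fibration over $(\C^2/\pm1)\times\C$. Take $\beta=0$. Direct images of degree $0$ line bundles on the fibers of $(T^*C)^3\to\C^3$ are balanced, and they identify $Y$ with $((T^*C)^2/\pm1)\times T^*C$. The singularity $(\C^4/\pm1)\times\C^2$ is $\Q$-factorial and terminal, so it has no crepant resolution.
\end{rmk}

\section{Degenerating a fiber in characteristic $p$}\label{Section: Degeneration}

Here we construct the degeneration described in the introduction. Fix a point $0\in B$. Shrink $B$ so that it is affine and has functions $b_1,\dots,b_n$ whose only common zero is $0$. Let $N_e\subset X$ be the complete intersection $b_1^e=\dots=b_n^e=0$. Write $X_0=N_1$ for this thickening of the fiber, $I$ for its ideal, and $\fa\subset I^2$ for the ideal of $N_{n+1}$.

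Let $\rho\colon X'\to X$ be a log resolution of $I$ obtained by blowing up smooth centers. Thus $I\cO_{X'}=\cO(-E)$, and $D=E_{\mathrm{red}}$ has simple normal crossings. Put $J=\cO(-D)$.

\begin{lm}\label{Lemma: Primitive}
There are a finite affine cover $\{U_i\}$ of $X$, $1$-forms $\eta_i$ on $U_i$, and an additive cocycle $f_{ij}\in\cO(U_i\cap U_j)$ such that
$$d\eta_i\equiv\sigma\bmod I,\qquad \alpha_{ij}:=\eta_i-\eta_j-df_{ij}\in\fa\,\Omega^1_X.$$
They can be chosen so that, on an affine refinement of $\{\rho^{-1}U_i\}$, there are functions $c_i$ with
$$\eta_i':=\rho^*\eta_i-dc_i\in J\,\Omega^1_{X'}(\log D),\qquad f'_{ij}:=\rho^*f_{ij}-c_i+c_j\in J.$$
\end{lm}
\begin{proof}
The de Rham complex of the completion $\widehat X$ along $X_0$ computes $H^*(X_0,\C)$ \cite[Theorem~IV.1.1]{Har}. The complex $\widetilde\Omega_D^\bullet=\Omega^\bullet_{X'}/J\Omega_{X'}^\bullet(\log D)$ computes $H^*(D,\C)$. Now $R\rho_*\C$ is the direct sum of $\C$ and a complex in degrees $\geq2$. So by proper base change, $H^*(X_0,\C)\to H^*(D,\C)$ is injective, and it is bijective in degree $1$.

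The form $\sigma$ vanishes on each component of $D$, so it maps to zero in $\widetilde\Omega^2_D$. By injectivity, $\sigma$ is the \v Cech--de Rham coboundary of a cochain $(\eta_i,f_{ij})$ on $\widehat X$. The image of this cochain in $\widetilde\Omega^\bullet_D$ is a $1$-cocycle. After subtracting a $1$-cocycle on $\widehat X$, we may assume that it is a coboundary, which gives the $c_i$.

It remains to make the data algebraic. By the theorem on formal functions for $H^1(X,\cO_X)$, the cocycle $f_{ij}$ is congruent to an algebraic cocycle modulo any given power of $I$. Each $\eta_i$ can also be approximated by an algebraic form. The required conditions only involve $(\eta_i,f_{ij})$ modulo a fixed power of $I$.
\end{proof}

Fix an integer $r_0$. For $r\le r_0$, let $M_r$ be the moduli space of balanced sheaves of multiplicity $r$ on $X_0$, and let $M_r^s$ be its stable locus. Spread out all the data chosen so far over a subring $R\subset\C$ that is smooth over $\mathbf Z$, and localize $R$ so that their properties persist on the fibers. The spaces $M_r$ are then projective over $R$.

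Choose $d$ such that $d\beta$ is the class of a line bundle. From now until the end of Section~\ref{Section: Sheaves}, we work over the algebraic closure $k$ of the residue field at a closed point of $\Spec R$, of large characteristic $p\equiv1\bmod d$. A quantity is \textbf{bounded} if it has a bound independent of this point. The map $R\to k$ lifts to $W_2(k)$.

Let $F\colon X\to X^{(1)}$ be the relative Frobenius. We identify sheaves and cycles on $X^{(1)}$ with those on $X$ using the isomorphism of schemes $X^{(1)}\to X$. Then $F^*$ acts on $CH^*(X)_\Q$ as the automorphism $\psi$ that multiplies $CH^j$ by $p^j$.

\subsection{An Azumaya algebra}
Let $s$ be a variable and let $\cD_{U_i}$ be the sheaf of crystalline differential operators. Glue the algebras $\cD_{U_i}[s]$ by identifying a vector field $v\in\cD_{U_j}$ with $v+s\,v(f_{ij})\in\cD_{U_i}[s]$, and call the result $\cD^f$. The central elements
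$$z_i(v)=v^p-v^{[p]}+s^p\eta_i(v)^p\in\cD_{U_i}[s]$$
satisfy $z_i(v)-z_j(v)=s^p\alpha_{ij}(v)^p$. So we can form the quotient
$$\overline\cD=\cD^f/(\fa^{[p]},z_i(v)).$$
Since $\cD_{U_i}$ is Azumaya over $T^*U_i^{(1)}$ \cite[Theorem~2.2.3]{BMR}, this is an Azumaya algebra of degree $p^{2n}$ on $N_{n+1}^{(1)}\times\A^1_s$. A local splitting module is the same as an invertible $\cO_X[s]/\fa^{[p]}$-module with flat connections $\nabla_i$ over $U_i$ such that
\begin{equation}\label{Eqn: Splitting}
\nabla_j=\nabla_i+s\,df_{ij},\qquad \nabla_i\text{ has $p$-curvature }v\mapsto-s^p\eta_i(v)^p.
\end{equation}
At $s=0$, the trivial connection gives the splitting module $F_*\cO_X$.

\begin{pr}\label{Prop: Split}
On $X_0^{(1)}\times\A^1_s$ we have $\overline\cD=\cEnd(\cN)$ for a vector bundle $\cN$ whose restriction to $s=0$ is $F_*\cO_X|_{X_0^{(1)}}$.
\end{pr}
\begin{proof}
We first split the algebra on $X'$ by a formula and then descend by taking a determinant.

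\emph{Step 1: splitting on $X'$.} Solutions of \eqref{Eqn: Splitting} can be pulled back along $\rho$, and replacing $\nabla_i$ by $\nabla_i+s\,dc_i$ replaces $(\rho^*\eta,\rho^*f)$ by $(\eta',f')$. So the pullback of the gerbe of splittings of $\overline\cD$ is the gerbe of solutions of \eqref{Eqn: Splitting} on $X'$ for $(\eta',f')$. We construct a global solution. We calculate modulo $\fa^{[p]}$. As $p$ is large, $J^{p-1}\subset\fa\cO_{X'}$, so $J^{p(p-1)}=0$ and $\exp$ is defined on $J^p$.

Refine the cover so that each member has \'etale coordinates adapted to $D$. Let $\varphi_i$ be the lift of Frobenius over $W_2(k)$ that raises them to the $p$th power. Put $\delta_i(f)=(\varphi_i^*f-f^p)/p$, and let $\zeta_i=\varphi_i^*/p$ on $\Omega^1(\log D)$. As in \cite[Sections~2 and 4.2]{DI}, $\zeta_i$ is $p$-linear, takes values in closed forms, and lifts the inverse Cartier operator. There are $p$-linear maps $h_{ij}\colon\Omega^1(\log D)\to\cO$ with
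$$\zeta_i-\zeta_j=dh_{ij},\qquad h_{ij}(df)=\delta_i(f)-\delta_j(f),\qquad h_{ij}+h_{jl}=h_{il}.$$
Also $\zeta_i(df)=f^{p-1}df+d\delta_i(f)$ and $\delta_i(J)\subset J^p$.

Let $\operatorname{AH}(x)=\exp(x+x^p/p+\cdots)$ be the Artin--Hasse series. For a section $f$ of $J$ over $W_2(k)$, set
$$e_i(f)=\operatorname{AH}(sf)\exp(s^p\delta_i(f)).$$
Put $w(x,y)=(x^p+y^p-(x+y)^p)/p$. Modulo terms of degree $\geq p^2$, we have $\operatorname{AH}(x)\operatorname{AH}(y)=\operatorname{AH}(x+y)\exp w(x,y)$. Also $\delta_i(f+g)=\delta_i(f)+\delta_i(g)+w(f,g)$. Therefore
\begin{gather*}
e_i(f+g)=e_i(f)e_i(g),\qquad e_i(f)/e_j(f)=\exp(s^ph_{ij}(df)),\\
d\log e_i(f)=s\,df+s^p\zeta_i(df).
\end{gather*}
Now define
$$\gamma_i=s^p\zeta_i(\eta_i'),\qquad g_{ij}=e_i(f'_{ij})\exp(s^ph_{ij}(\eta'_j)).$$
The form $\eta_i'-\eta'_j-df'_{ij}=\rho^*\alpha_{ij}$ lies in $\fa\Omega^1$, so the $p$-linear maps $\zeta$ and $h$ kill it. Hence
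\begin{align*}
g_{ij}g_{jl}g_{il}^{-1}&=\exp\bigl(s^ph_{ij}(\eta_j'-\eta_l'-df'_{jl})\bigr)=1,\\
d\log g_{ij}&=s\,df'_{ij}+\gamma_i-\gamma_j.
\end{align*}
Take the line bundle with local generators $\ell_i=g_{ij}\ell_j$, and set $\nabla_i\ell_i=\gamma_i\ell_i$. These connections are flat, and $\nabla_j=\nabla_i+s\,df'_{ij}$. The $p$-curvature of $\nabla_i$ is $\gamma_i(v)^p-s^p\eta_i'(v)^p$. The first term vanishes because $\gamma_i\in J^{p-1}\Omega^1$. So we have a solution of \eqref{Eqn: Splitting}, and it is the trivial one at $s=0$.

\emph{Step 2: descent.} We omit the superscript $(1)$. Step 1 trivializes the gerbe on $(n+1)E\times\A^1$. Let $\widetilde X_0$ be the derived fiber product $X'\times_XX_0$. We claim that $\widetilde X_0\to X_0\to N_{n+1}$ factors, up to homotopy, through $(n+1)E$.

Let $x$ be the canonical section of $\cO(E)$. Its class in $\pi_0\Gamma(\widetilde X_0,\cO(E))$ vanishes on the open set where $b_a$ generates $I\cO_{X'}$. These $n$ open sets cover, so $x^n=0$, and $\widetilde X_0\to X'$ factors through $nE$. We thus have two $X$-morphisms $\widetilde X_0\to N_n$, one through $nE$ and one through $X_0$. An $X$-morphism to $N_e$ is a choice of null-homotopy of each $b_a^e$, and composing with $N_n\to N_{n+1}$ multiplies the $a$th null-homotopy by $b_a$. Two null-homotopies differ by an element of $\pi_1\Gamma(\widetilde X_0,\cO)$, a group killed by $b_a$. So the two morphisms to $N_{n+1}$ are homotopic, which proves the claim.

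We obtain a twisted line bundle on $\widetilde X_0\times\A^1$. The morphism $\widetilde X_0\to X_0$ is a base change of $\rho$, so it is proper and of finite Tor dimension. The direct image is therefore a twisted perfect complex on $X_0\times\A^1$. At $s=0$ it is the restriction of $R\rho_*\cO_{X'}$, so it has rank $1$. Its determinant is then a line bundle twisted by the same gerbe, and this splits $\overline\cD$. Tensoring the splitting module with a line bundle on $X_0$ gives the stated normalization at $s=0$.
\end{proof}

\subsection{The degeneration}
We now let $s$ tend to infinity. Put $K=k((t))$.

\begin{pr}\label{Prop: Algebra}
There is a coherent sheaf of algebras $\Lambda$ on $X_0^{(1)}\times\Spec k[[t]]$, flat over $k[[t]]$, with the following properties.
\begin{enumerate}
\item $\Lambda_K=\cEnd(\cN_K)$, where $\cN_K$ is the fiber of $\cN$ at $s=t^{-4}$.
\item $\Lambda_0=\Lambda/t\Lambda$ is flat over a central subalgebra $k[u_1,\dots,u_n]/(u_1^p,\dots,u_n^p)$, and $\Lambda_0/(u)=F_*\cEnd(S|_{X_0})$. Here $S$ is a vector bundle on $X$ with $\ch(S)=p^n\,\theta/\psi(\theta)$.
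\end{enumerate}
\end{pr}
\begin{proof}
Specialize $\cD^f$ at $s=t^{-4}$ over $k[t^{\pm1}]$. Put $u_a=b_a/t$ and $\widetilde\cO=\cO_X[t,u]/(tu_a-b_a)$. Both $\widetilde\cO$ and $\widetilde\cO/(u_a^p)$ are complete intersections in which $t=0$ has codimension $1$, so they are $t$-torsion-free. On $U_i$, consider the subalgebra generated by $\widetilde\cO$ and the operators
$$\xi_i(v)=t^2v+t^{-2}\eta_i(v).$$
We have $\xi_i(v)-\xi_j(v)=t^{-2}\alpha_{ij}(v)\in(u)^2$, because $\fa\subset I^2$. So these subalgebras glue. For $g\in\cO_X$,
\begin{gather*}
[\xi_i(v),g]=t^2v(g),\qquad[\xi_i(v),u_a]=t\,v(b_a),\\
[\xi_i(v),\xi_i(w)]=d\eta_i(v,w)+t^2\xi_i([v,w]).
\end{gather*}
Hence, for coordinate vector fields $\partial_1,\dots,\partial_{2n}$, the ordered monomials in the $\xi_i(\partial_c)$ form a basis over $\widetilde\cO$. Jacobson's formula gives
$$t^{2p}z_i(\partial_c)=\xi_i(\partial_c)^p-t^{2p-4}\partial_c^{p-1}(\eta_i(\partial_c)).$$
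Moreover $t^{2p}(z_i(v)-z_j(v))=(t^{-2}\alpha_{ij}(v))^p$ lies in $(u_1^p,\dots,u_n^p)$.

Let $\Lambda$ be the quotient by the central elements $u_a^p$ and $t^{2p}z_i(v)$, with scalars extended from $k[t]$ to $k[[t]]$. It is locally free over $\widetilde\cO/(u_a^p)$, on the monomials with exponents less than $p$. So it is coherent on $X_0^{(1)}\times\Spec k[[t]]$ and flat over $k[[t]]$. Inverting $t$ gives the restriction of $\overline\cD$, and (1) follows from Proposition~\ref{Prop: Split}.

Modulo $t$, the ring $\widetilde\cO/(u_a^p)$ becomes $\cO_{X_0}[u]/(u_a^p)$ and is central. Modulo $(t,u)$, the $\xi_i$ glue, and we get the restriction to $X_0$ of the bundle $\mathcal W$ of reduced Weyl algebras. This is the $\cO_X$-algebra generated by $T_X$ with relations $vw-wv=\sigma(v,w)$ and $v^p=0$. Since $\sigma$ is nondegenerate, its fiber is a matrix algebra of degree $p^n$, and $\mathcal W$ is associated to the symplectic frame bundle by a homomorphism $\mathrm{Sp}_{2n}\to\mathrm{PGL}_{p^n}$. As $\mathrm{Sp}_{2n}$ is simply connected, this lifts to a linear representation. So $\mathcal W=\cEnd(S_0)$ for an associated bundle $S_0$.

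Characters of $\mathrm{Sp}_{2n}$ are self-dual, so $\ch(S_0)^2=\ch(\mathcal W)$. The algebra $\mathcal W$ is filtered with associated graded $\operatorname{Sym}(T_X)/(v^p)$. In terms of the Chern roots $x$ of $T_X\cong T_X^\vee$, this gives
$$\ch(\mathcal W)=\prod_x\frac{1-e^{-px}}{1-e^{-x}}=p^{2n}\,\td/\psi(\td).$$
Take $S=S_0\otimes\cO((p-1)\beta)$, which is defined because $p\equiv1\bmod d$.
\end{proof}

\subsection{Limits of balanced sheaves}
By Lemma~\ref{Lemma: Bundle}, choose a bundle $G_p$ on $X^{(1)}$ with $\ch(G_p)/\rk G_p=\theta/\psi^{-1}(\td)$. Define stability of a $\Lambda$-module $U$ using the polynomial
$$H_U(a)=\chi(U\otimes G_p\otimes L^a)/\rk G_p.$$
The bundle $\cN_K$ is algebraically equivalent to the restriction of $F_*\cO_X$, and $\ch(F_*\cO_X)\td=F_*\td=p^{2n}\psi^{-1}(\td)$. Riemann--Roch and Proposition~\ref{Prop: Algebra} now give, for every coherent sheaf $Q$ on $X_0$,
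\begin{equation}\label{Eqn: Scaling}
H_{Q\otimes\cN_K}(a)=p^{2n}h_Q(a),\qquad H_{F_*(Q\otimes S)}(a)=p^nh_Q(pa).
\end{equation}
The two agree exactly when $h_Q$ is a multiple of $a^n$. This is the reason for considering balanced sheaves.

Let $\bM_r$ be the projective $k[[t]]$-scheme of semistable $\Lambda$-modules with $H_U(a)=p^{2n}ra^n/n!$. By \eqref{Eqn: Scaling}, the functor $Q\mapsto Q\otimes\cN_K$ identifies its generic fiber with $M_r^{(1)}\otimes_kK$.

A stable $\Lambda_0$-module is killed by the central nilpotent elements $u_a$. So the Jordan--H\"older factors of a module in the special fiber have the form $F_*(Q\otimes S)$ with $Q$ stable and balanced. We denote such a factor simply by $Q$. We get a finite bijection from $M_r$ to the special fiber. On the stable locus of the special fiber, $u_a$ acts on the universal family as multiplication by a function $u_a$ with $u_a^p=0$. The zero scheme of these functions is $M_r^s$.

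\begin{co}\label{Co: Degree}
There is an ample line bundle $\nu$ on $M_r$, defined over $R$, with the following property. If $Z\subset M^{(1)}_r$ is a closed subvariety of dimension $m$ and $Z_0$ is the special fiber of the closure of $Z_K$ in $\bM_r$, then the cycle $[Z_0]$ has $\nu$-degree at least $p^m$.
\end{co}
\begin{proof}
For a family $\cU$ of balanced sheaves over a smooth projective curve $\Gamma$, put
$$\mu_j(\cU)=\int_{X\times\Gamma}\ch(\cU)\,\theta\,L^j/j!.$$
This vanishes for $j>n$, because $X_0$ has dimension $n$. The degree of $\det R\Gamma(\cU\otimes G\otimes L^a)$ is $\rk G\cdot\sum a^j\mu_j$. So the degree of \eqref{Eqn: Ample} is a positive multiple of $\sum_{j<n}(a'^{\,j-n}-a^{j-n})\mu_j$. As $a'$ varies, these expressions span the same $\Q$-vector space as $\mu_0,\dots,\mu_{n-1}$. Thus each $\mu_j$ with $j<n$ is the numerical class of a $\Q$-line bundle on $M_r$ defined over $R$. Fix an ample $\nu=\sum_{j<n}m_j\mu_j$, scaled so that every $m_j\mu_j$ is a line bundle.

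The calculation that gave \eqref{Eqn: Scaling} applies equally over $\Gamma$. It shows that the determinant of cohomology of the twist by $G_p\otimes L^a$ has degree
$$\rk G_p\cdot p^{2n}\sum a^j\mu_j\ \text{ for }\cU\otimes\cN_K,\qquad \rk G_p\cdot p^n\sum(pa)^j\mu_j\ \text{ for }F_*(\cU\otimes S).$$
Take linear combinations of the line bundles \eqref{Eqn: Ample} on $\bM_r$ as above. For each $j<n$ we obtain a $\Q$-line bundle $\lambda_j$ that is numerically $\mu_j$ on the special fiber and $p^{n-j}\mu_j$ on the generic fiber. Intersection numbers with $\sum m_j\lambda_j$ are constant in flat families, so
$$\nu^m\cdot[Z_0]=p^m\Bigl(\sum_{j<n}p^{n-j-1}m_j\mu_j\Bigr)^m\cdot[Z].$$
The left side is positive, and the right side is an integer multiple of $p^m$.
\end{proof}

\section{Duality for Lagrangian fibrations}\label{Section: Duality}

We now compare the lower bound of Corollary~\ref{Co: Degree} with upper bounds that are uniform in $p$. This gives the finiteness theorem, from which we deduce Hypothesis~\ref{Hypothesis}.

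\subsection{Sheaves on a singular fiber}\label{Section: Sheaves}
Call two stable balanced sheaves \textbf{linked} if $\Ext_X^*(Q,Q')\neq0$. This relation is reflexive and symmetric. Call a balanced sheaf, or a module in the special fiber of $\bM_r$, \textbf{connected} if its Jordan--H\"older factors form a connected graph under linkage.

\begin{lm}\label{Lemma: Ext}
Let $Q$ and $Q'$ be quasi-coherent sheaves on $X_0$. The first nonzero group $\Ext^i(Q,Q')$, and its degree $i$, are the same whether computed on $X$, on $X_0$, or over $\Lambda_0$.
\end{lm}
\begin{proof}
Near $X_0$, the sheaf $\cO_X$ is flat over $k[b]$. So there is a spectral sequence
$$\Ext^i_{X_0}\bigl(Q\otimes_k\operatorname{Tor}_j^{k[b]}(k,k),Q'\bigr)\Rightarrow\Ext_X^{i+j}(Q,Q').$$
This compares $X_0$ with $X$. The same sequence for $k[u]/(u_a^p)\to\Lambda_0$ compares $X_0$ with $\Lambda_0$.
\end{proof}

\begin{lm}\label{Lemma: Connected}
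Consider a flat family over a discrete valuation ring, either of balanced sheaves (in any characteristic) or of modules parametrized by $\bM_r$. If the generic member is geometrically stable, then the geometric special member $U$ is connected.
\end{lm}
\begin{proof}
We may take the ring complete with algebraically closed residue field. If $U$ is not connected, its factors fall into two sets with no $\Ext$ groups between them; over $\Lambda_0$ this uses Lemma~\ref{Lemma: Ext}. So $U=U'\oplus U''$ with $\Ext^1(U',U'')=\Ext^1(U'',U')=0$. Let $e$ be the projector onto $U'$. The obstruction $o\in\Ext^1(U,U)$ to lifting $e$ from one infinitesimal order to the next satisfies $o=eo+oe$. It is thus off-diagonal, hence zero. So $e$ lifts to an idempotent at every order. By Grothendieck's existence theorem the generic member decomposes, a contradiction.
\end{proof}

We will also use a standard consequence of cohomology and base change. Let $\cU_1$ and $\cU$ be flat families of sheaves, or of $\Lambda$-modules, over a noetherian base. Resolving $\cU_1$ by sums of very negative twists of the algebra shows that, in any bounded range of degrees, $\RHom(\cU_1,\cU)$ is computed locally and universally by a complex $C^\bullet$ of vector bundles on the base. So the $\Ext$ groups are semicontinuous. Where the fiberwise $\Ext^j$ vanish for $j<i$, we may take $C^j=0$ for $j<i$. The cokernel $\cH(\cU_1)$ of $(C^{i+1})^\vee\to(C^i)^\vee$ then satisfies
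\begin{equation}\label{Eqn: Represent}
\Hom(\cH(\cU_1),N)=\Ext^i(\cU_1,\cU\otimes N)
\end{equation}
for all quasi-coherent $N$ on an affine open subset. Its formation commutes with base change, and its support is the locus where $\Ext^i\ne0$.

\begin{tm}[Finiteness]\label{Theorem: Finiteness}
The following hold on every fiber of a Lagrangian fibration.
\begin{enumerate}
\item Every balanced sheaf is Cohen--Macaulay.
\item A stable balanced sheaf is linked to only finitely many stable balanced sheaves of any given multiplicity.
\item $\dim M_r^s\le n$ for every $r$.
\end{enumerate}
\end{tm}
\begin{proof}
It suffices to treat stable sheaves of multiplicity at most $r_0$, since $r_0$ is arbitrary. Each assertion is then a constructible condition on $\Spec R$. By Dirichlet's theorem, the closed points of large characteristic $p\equiv1\bmod d$ are dense. So it is enough to argue over $k$ with $p$ large. All multiplicities below are at most $r_0$.

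If $Q$ is a stable balanced sheaf on $X_0^{(1)}$, then $Q\otimes\cN_K$ extends to a flat family $\cQ$ over $k[[t]]$ with semistable special fiber $\cQ_0$. We write $Q_1,\dots,Q_l$ for the Jordan--H\"older factors of $\cQ_0$. They are stable and balanced, and $l\le r_0$.

(1) Put $\operatorname{def}(Q)=\bigoplus_{j>n}\cExt_X^j(Q,\cO_X)$. This sheaf has dimension less than $n$, and it vanishes exactly when $Q$ is Cohen--Macaulay. Suppose that it does not always vanish. Choose $Q$ so that its dimension $m$ is as large as possible, and write $\deg_m$ for the coefficient of $a^m/m!$ in a Hilbert polynomial. Since the sheaves $Q_c$ lie in a family of finite type over $R$, the numbers $\deg_m\operatorname{def}(Q_c)$ are bounded.

Regard $\cQ$ as a sheaf on $X^{(1)}\times\Spec k[[t]]$. The reduction of $\cExt^j(\cQ,\cO)$ modulo $t$ injects into $\cExt^j(\cQ_0,\cO)$. Duality for $F$ gives
$$\operatorname{def}(F_*(Q_c\otimes S))=F_*(\operatorname{def}(Q_c)\otimes S^\vee).$$
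Now $\cN$ has rank $p^{2n}$, $S$ has rank $p^n$, and $F^*L=L^p$. Therefore
$$p^{2n}\le\deg_m\operatorname{def}(Q\otimes\cN_K)\le\deg_m\operatorname{def}(\cQ_0)\le p^{n+m}\sum_c\deg_m\operatorname{def}(Q_c).$$
As $m<n$, this is impossible for large $p$.

(2) Let $Z^i_r(Q)\subset M_r^s$ be the closed set of $Q'$ such that $\Ext_X^j(Q,Q')\ne0$ for some $j\le i$. Suppose that (2) fails, and make the following choices in order.
\begin{itemize}
\item Let $r$ be minimal such that $Z_r^{2n}(Q)$ is infinite for some $Q$.
\item Let $m\ge1$ be the largest dimension of $Z_r^{2n}(Q)$, as $Q$ varies.
\item Let $i$ be minimal such that $\dim Z_r^i(Q)=m$ for some $Q$.
\end{itemize}
Fix such a $Q$, and let $Z$ be the closure of an $m$-dimensional component of $Z_r^i(Q)$. Transport both to $X^{(1)}$. Let $\overline Z$ be the closure of $Z_K$ in $\bM_r$, with special fiber $Z_0$. We show that $[Z_0]$ has bounded degree, contradicting Corollary~\ref{Co: Degree}.

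First, the generic points of $Z_0$ are stable. Indeed, any point of $Z_0$ is represented by the special member $U$ of a family over a discrete valuation ring whose generic point maps to that of $\overline Z$. By Lemma~\ref{Lemma: Ext} and semicontinuity, $\Ext^j_{\Lambda_0}(\cQ_0,U)\neq0$ for some $j\le i$. So some factor of $U$ is linked to some $Q_c$. By Lemma~\ref{Lemma: Connected}, $U$ is connected. If $U$ is not stable, then its factors number at most $r$ and all have multiplicity less than $r$. Minimality of $r$ then leaves finitely many possibilities for them. Thus $Z_0$, which has pure dimension $m\geq1$, has only finitely many points that are not stable.

Next we bound the multiplicity of $Z_0$ at a generic point $z$. By minimality of $i$, the point $z$ lies in no $Z_r^{i-1}(Q_c)$. So $\Ext^j_{\Lambda_0}(Q_c,-)$ and $\Ext^j_{\Lambda_0}(\cQ_0,-)$ vanish at $z$ for $j<i$. Taking $\cU$ in \eqref{Eqn: Represent} to be the universal family, we get a sheaf $\cH(\cQ)$ on an \'etale neighborhood of $z$ in $\bM_r$. Its support contains the reduced scheme $\overline Z$, and its reduction modulo $t$ is $\cH(\cQ_0)$. Hence
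\begin{equation}\label{Eqn: Length}
\length\cO_{Z_0,z}\le\length\cH(\cQ_0)_z\le\sum_c\length\cH(Q_c)_z.
\end{equation}
The second inequality holds because the vanishing in degrees less than $i$ makes $\cH$ right exact on the Jordan--H\"older filtration.

The elements $u_a$ kill $Q_c$, so by \eqref{Eqn: Represent} they kill $\cH(Q_c)$. Thus $\cH(Q_c)$ is a sheaf on $M_r^s$. By Lemma~\ref{Lemma: Ext}, it coincides with the sheaf defined by \eqref{Eqn: Represent} using $\Ext^i_X$ and the universal family on $M_r^s\setminus Z_r^{i-1}(Q_c)$. This last sheaf makes no reference to $\Lambda$. It belongs to a family of finite type over $R$, parametrized by the possible $Q_c$. So the number of components of its support, their degrees, and its generic lengths along them are all bounded. By the choice of $m$, its support has dimension at most $m$. Summing \eqref{Eqn: Length} over $z$, weighted by degree, shows that $[Z_0]$ has bounded degree.

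(3) By (2), one factor of a connected module determines the others up to finitely many choices. Therefore:
\begin{itemize}
\item[$(*)$] the connected modules whose factors have multiplicity less than $r$ form a locus of dimension at most $\max_{r'<r}\dim M^s_{r'}$.
\end{itemize}
Suppose that $r$ is minimal with $m=\dim M_r^s>n$. Let $Z$ be the closure of an $m$-dimensional component. By $(*)$ and Lemma~\ref{Lemma: Connected}, each generic point $z$ of $Z_0$ is stable, and hence is a generic point of $M_r^s$. In the special fiber of $\bM_r$, the scheme $M_r^s$ is cut out by $n$ functions whose $p$th powers vanish. So
$$\length\cO_{Z_0,z}\le p^n\length\cO_{M_r^s,z}.$$
The degree of $[Z_0]$ is therefore at most a bounded multiple of $p^n$. This again contradicts Corollary~\ref{Co: Degree}.
\end{proof}

\subsection{Proof of duality}
We return to the complex numbers and to the notation of Section~\ref{Section: Criterion}.

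\begin{co}[Duality]\label{Co: Duality}
Every Lagrangian fibration satisfies Hypothesis~\ref{Hypothesis}, so $\Phi\colon D^b(Y,\cA)\to D^b(X)$ is an equivalence. The fibers of $Y\to B$ have pure dimension $n$. The sheaf $\cP$ is maximal Cohen--Macaulay on $X\times_BY$ and flat over $X$.
\end{co}
\begin{proof}
Every $Q_{y'}$ is S-equivalent to a limit of stable sheaves, so it is connected by Lemma~\ref{Lemma: Connected}. Suppose that $\Ext^*(Q_y,Q_{y'})\ne0$. Then the two sheaves lie on the same fiber, and some factor of $Q_{y'}$ is linked to a factor of $Q_y$. The number and the multiplicities of the factors are bounded by the degree of a smooth fiber. So Theorem~\ref{Theorem: Finiteness}(2) leaves finitely many possibilities for $Q_{y'}$. Since $Y\to M$ is finite, Hypothesis~\ref{Hypothesis} holds, and Theorem~\ref{Theorem: Criterion} applies.

In the same way, one factor of $Q_y$ determines $y$ up to finitely many choices. By Theorem~\ref{Theorem: Finiteness}(3), the fibers of $Y\to B$ have dimension at most $n$. As $Y$ is irreducible of dimension $2n$, they have pure dimension $n$, and $X\times_BY$ has dimension $3n$.

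Let $\mathbf y$ be a system of parameters of $\cO_{Y,y}$. Since $\cA$ is Cohen--Macaulay, the Koszul complex of $\mathbf y$ on $\cP$ computes $\Phi(\cA_y/\mathbf y\cA_y)$. By Lemma~\ref{Lemma: Basic} this is an iterated extension of balanced sheaves. By Theorem~\ref{Theorem: Finiteness}(1) it is a Cohen--Macaulay sheaf of dimension $n$. So $\cP$ has depth $3n$ at every closed point of its support. Finally, $X$ is smooth of dimension $2n$ and the fibers of $X\times_BY\to X$ have dimension $n$. A Cohen--Macaulay sheaf of dimension $3n$ on $X\times_BY$ is therefore flat over $X$.
\end{proof}

\begin{co}\label{Co: Symplectic}
$Y$ is a symplectic variety, and the general fiber of $Y\to B$ is Lagrangian.
\end{co}
\begin{proof}
Call a rational differential form on a variety over $B$ \emph{regular} if it is holomorphic on a smooth birational model that is proper over $B$. This does not depend on the model. A form is regular if and only if its pullback under a dominant generically finite map over $B$ is regular.

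After shrinking $B^\circ$, the torsors $X^\circ$ and $Y^\circ$ have finite order. Multiplication by their orders, followed for $X^\circ$ by the polarization, gives finite \'etale maps
$$X^\circ\longrightarrow\Pic^0(X^\circ/B^\circ)\longleftarrow Y^\circ.$$
Locally over $B^\circ$, the first map is the quotient by a finite group of translations. By the Arnold--Liouville theorem, translation by a torsion section is the flow of a closed $1$-form on the base, so it preserves $\sigma$. Thus $\sigma$ descends to $\Pic^0$. It pulls back to a regular symplectic form $\tau$ on $Y^\circ$ with Lagrangian fibers.

It remains to show that $\tau^n$ generates $\omega_Y$. Work locally over $B$ and let $\omega$ be a generator, which exists by Theorem~\ref{Theorem: Criterion}. It is regular because $Y$ has rational singularities. On $Y^\circ$ we have $\omega=g\tau^n$ for a function $g$ on $B^\circ$. The corresponding form $g\sigma^n$ on $X^\circ$ is then regular, so $g$ is a regular function on $B$. Since $\tau^n=g^{-1}\omega$ is regular, $g^{-1}$ is a regular function on $Y$. So $g$ is a unit.
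\end{proof}

\begin{thebibliography}{BKTV}

\bibitem[Alp]{Alp} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[Ari]{Ari} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[AF]{AF} D.~Arinkin and R.~Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. \textbf{165} (2016).

\bibitem[Bai]{Bai} D.~Z.~Bai, \emph{Arinkin's sheaf and Hilbert schemes}, arXiv:2611.26699.

\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{McKay equivalence for symplectic resolutions of singularities}, arXiv:math/0401002.

\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008).

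\bibitem[BKTV]{BKTV} E.~Bogdanova, D.~Kubrak, R.~Travkin, and V.~Vologodsky, \emph{The canonical twistor quantization of symplectic varieties in characteristic $p$}, arXiv:2211.17261.

\bibitem[BV]{BV} E.~Bogdanova and V.~Vologodsky, \emph{On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$}, arXiv:2011.08259.

\bibitem[BM]{BM} T.~Bridgeland and A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[DI]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem[EGK]{EGK} E.~Esteves, M.~Gagn\'e, and S.~Kleiman, \emph{Autoduality of the compactified Jacobian}, J. London Math. Soc. \textbf{65} (2002).

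\bibitem[Har]{Har} R.~Hartshorne, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{45} (1975).

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Kal]{Kal} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Kas]{Kas} J.~L.~Kass, \emph{Autoduality holds for a degenerating abelian variety}, arXiv preprint, 2015.

\bibitem[Kim]{Kim} Y.-J.~Kim, \emph{The dual Lagrangian fibration of known hyper-K\"ahler manifolds}, arXiv:2109.03987.

\bibitem[LSZ]{LSZ} G.~Lan, M.~Sheng, and K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. \textbf{22} (2015).

\bibitem[La14]{La14} A.~Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. \textbf{19} (2014).

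\bibitem[La15]{La15} A.~Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. \textbf{199} (2015).

\bibitem[Lar]{Lar} A.~Larsen, \emph{Fourier duality on compactified Prym fibrations}, arXiv:2609.31604.

\bibitem[Mat]{Mat} D.~Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. \textbf{7} (2000).

\bibitem[MSY]{MSY} D.~Maulik, J.~Shen, and Q.~Yin, \emph{Dualizable abelian fibrations}, arXiv:2602.19318.

\bibitem[MRV]{MRV} M.~Melo, A.~Rapagnetta, and F.~Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}, Geom. Topol. \textbf{23} (2019).

\bibitem[Muk]{Muk} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981); \emph{Fourier functor and its application to the moduli of bundles on an abelian variety}, Adv. Stud. Pure Math. \textbf{10} (1987).

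\bibitem[OV]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007).

\bibitem[PT]{PT} T.~P\u{a}durariu and Y.~Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, arXiv:2508.19624.

\bibitem[Saw]{Saw} J.~Sawon, \emph{Derived equivalence of holomorphic symplectic manifolds}, arXiv:math/0404365; \emph{Twisted Fourier--Mukai transforms for holomorphic symplectic fourfolds}, arXiv:math/0509222.

\bibitem[Sim]{Sim} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem[SVdB]{SVdB} J.~T.~Stafford and M.~Van den Bergh, \emph{Noncommutative resolutions and rational singularities}, Michigan Math. J. \textbf{57} (2008).

\bibitem[Tod]{Tod} Y.~Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359; \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

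\bibitem[To\"e]{Toe} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007).

\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[Yu]{Yu} H.~Yu, \emph{Autoduality of compactified Pryms for \'etale double covers of curves with planar singularities}, arXiv:2605.29432.

\end{thebibliography}
\end{document}
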